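\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,parskip}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\Ent}{\mathcal H}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\HR}{\mathrm{H\&R}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\tmix}{\tau_{\operatorname{mix}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\law}{\operatorname{Law}}

\title{Cutoff for Hit-and-Run in Convex Bodies\\ and a Coupling with Reflecting Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

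\begin{abstract}
We prove that Hit-and-Run, started at a typical point, exhibits total variation cutoff in every sequence of isotropic convex bodies of growing dimension. Its mixing time is asymptotic to that of reflecting Brownian motion divided by the mean squared jump per coordinate. In the cube, this is $2\pi^{-3}d^2\log d$ steps. For all convex bodies that are not flat, in an explicit sense, we show that cutoff is equivalent to the product condition and occurs at the same location. The proof rests on two estimates valid in every convex body and from every interior starting point: a coupling of Hit-and-Run with a time-changed reflecting Brownian motion, and a Wasserstein-to-entropy regularization bound derived from the functional Santal\'o inequality.
\end{abstract}

\section{Introduction}

Hit-and-Run samples from the uniform distribution $\mu$ on a convex body $K\subset\R^d$ by repeatedly drawing a uniformly random line through the current state and moving to a uniform point of the resulting chord \cite{Smith}. It needs neither coordinates nor a step size. The same features make it hard to analyze precisely, since the length of a step is random, depends on the state, and is comparable to the distance to the boundary along the line.

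Polynomial mixing time bounds go back to Lov\'asz \cite{Lovasz} and Lov\'asz and Vempala \cite{LV}. For isotropic bodies, i.e., when $\mu$ is centered with identity covariance, Chen and Eldan \cite{ChenEldan} obtained a nearly quadratic bound from a warm start, and Zhang \cite{Zhang} made its dependence on the warmness polylogarithmic. Kook and Vempala \cite{KV} bounded the relaxation time by $O(d^2C_P)$ when $K$ contains a unit ball, where $C_P$ is the Poincar\'e constant of $\mu$. Other classes of targets are treated in \cite{ALZ,LO26}. For Gaussian targets, Bou-Rabee, Eberle and Oberd\"orster \cite{BEO} determined the Wasserstein contraction rate up to a constant factor. They found it to be ballistic or superdiffusive in examples with one or two narrow directions, and diffusive in an example with three. Their coupling relies on the linear structure of Gaussian conditional distributions.

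These results leave open when Hit-and-Run actually mixes in a given body, and whether it does so abruptly. An abrupt transition is called a \emph{cutoff} \cite{Diaconis}. Salez \cite{Salez} proved that non-negatively curved diffusions have a cutoff under Peres' \emph{product condition}, which asks the mixing time to be much larger than the relaxation time. Pedrotti and Salez \cite{PS} gave a transport proof that also covers the proximal sampler, and Pedrotti \cite{Pedrotti} relaxed the curvature assumption. We know of no such curvature bound for Hit-and-Run in general convex bodies, and of no earlier cutoff result for it, even in the cube.

\paragraph{Main result on cutoff}
Throughout, $d\geq3$. Let $\pi_\HR$ be the transition kernel of Hit-and-Run, and let $(P_t)$ be the semigroup of reflecting Brownian motion in $K$ with generator $\frac12\Delta$. We start both processes at a point and average the distance to equilibrium over that point:
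\[ \beta_\HR(n)=\int\TV\bigl(\pi_\HR^n(x,\cdot),\mu\bigr)\,\mu(dx)\;,\qquad \beta_\BM(t)=\int\TV\bigl(P_t(x,\cdot),\mu\bigr)\,\mu(dx)\;. \]
Such an average is close to $0$, or to $1$, exactly when the distance is so for most starting points. Define
\[ \tmix(\eps)=\inf\{n:\beta_\HR(n)\leq\eps\}\;,\quad t_K=\inf\{t:\beta_\BM(t)\leq\tfrac12\}\;,\quad \sigma^2=\frac{\E|X_1-X_0|^2}{d-2}\;, \]
where $(X_n)$ is stationary Hit-and-Run. In Theorem~\ref{thm:iso} we prove that, for \emph{every} sequence of isotropic convex bodies with $d\to\infty$,
\begin{equation}\label{eq:main}
\tmix(\eps)\ =\ (1+o(1))\,\frac{t_K}{\sigma^2}\qquad\text{for all $\eps\in(0,1)$.}
\end{equation}
Table~\ref{tab} gives examples.

Isotropy can be replaced by a weaker condition. The normalized volumes of the shadows of $K$ define a norm, and with $v$ uniform on $\mathbb S^{d-1}$ we set
\begin{equation}\label{eq:Lambda}
\|z\|_K=|z|\,\frac{\vol_{d-1}(\operatorname{Proj}_{z^\perp}K)}{\vol(K)}\;,\qquad \Lambda(K)=\E\|v\|_K\,\bigl(\E\|v\|_K^{-5/2}\bigr)^{2/5}\;.
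\end{equation}
We call a family of bodies \emph{non-flat} if $\Lambda(K)$ is bounded. Theorem~\ref{thm:mix} shows that a non-flat sequence has a cutoff if and only if $t_K/C_P\to\infty$, and that \eqref{eq:main} then holds. The condition excludes the ballistic and superdiffusive geometries of \cite{BEO}, see Section~\ref{sec:examples}. We do not prove cutoff for those geometries, nor from worst-case starting points.

\begin{table}[t]
\centering
\begin{tabular}{|llll|}
\hline
$K$ & $\sigma^2$ & $t_K$ & $\tmix(\eps)$\\
\hline
unit ball & $\sim2d^{-2}$ & $\sim d^{-1}\log d$ & $\sim\frac12\,d\log d$\\
$[-1,1]^d$ & $\sim2\pi d^{-2}$ & $\sim4\pi^{-2}\log d$ & $\sim2\pi^{-3}d^2\log d$\\
isotropic & $\asymp\bigl(\vol(K)/\vol_{d-1}(\partial K)\bigr)^2$ & $\geq(1-o(1))\log d$ & $\sim t_K/\sigma^2$\\
\hline
\end{tabular}
\caption{\textit{Cutoff times of Hit-and-Run as $d\to\infty$. The symbol $\sim$ means that the ratio tends to one, and $\asymp$ that it stays between positive constants.}}
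\label{tab}
\end{table}

\paragraph{Main result on coupling}
Behind \eqref{eq:main} lies a statement that needs no assumption on the body or the interior starting point. We attach to Hit-and-Run a clock $T_n$, essentially the sum of its squared jump lengths divided by $d$. Theorem~\ref{thm:coupling} provides a reflecting Brownian motion $Y$ with $Y_0=X_0$ and
\[ \E|X_n-Y_{T_n}|^2\ \leq\ C\,\E T_n\,\log\frac{e\,nD^2}{\E T_n}\;, \]
where $D$ is the diameter of $K$ and $C$ is an absolute constant. For a stationary chain in a non-flat body, the logarithm can be dropped. Free Brownian motion covers a squared distance $d\,t$ in time $t$, so the error in all $d$ coordinates together is comparable to the displacement of a single coordinate.

\paragraph{General transport lemma for reflecting Brownian motion}
The coupling is built from the following inequality. We write $\W_p$ for the $L^p$-Wasserstein distance, $\Ent$ for relative entropy, and $\gamma_s$ for both $\mathcal N(0,sI_d)$ and its density. Reflecting Brownian motion solves
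\begin{equation}\label{eq:rbm}
dY_t=dB_t-\mathbf n_t\,dL_t\;,\qquad \mathbf n_t\cdot(Y_t-z)\geq0\quad\text{for all $z\in K$,}
\end{equation}
where $L$ increases only on $\partial K$ and $\mathbf n_t$ is an outer unit normal \cite{Tanaka}. It is the reversible diffusion with Dirichlet form $\frac12\int|\nabla f|^2d\mu$ \cite{BassHsu}.

\begin{lemma}\label{lem:transport}
For all $y\in K$, $s>0$ and probability measures $\nu$ on $K$,
\[ \W_2\bigl(\nu,P_s(y,\cdot)\bigr)^2\ \leq\ 2s\,\Ent\bigl(\nu\,|\,\mathcal N(y,sI_d)\bigr)\;. \]
\end{lemma}

The right-hand side does not involve the boundary of $K$. The lemma combines two classical facts, a transport inequality obtained from Girsanov's theorem as in \cite{DGW} and a heat kernel comparison as in \cite{LiYau}.

\begin{proof}
Suppose $\Ent(\nu|P_s(y,\cdot))<\infty$. By Girsanov's theorem, there is an adapted drift $b$ with $\frac12\E\int_0^s|b|^2\leq\Ent(\nu|P_s(y,\cdot))$ such that the solution $Y'$ of \eqref{eq:rbm} driven by $B+\int b$ and started at $y$ has law $\nu$ at time $s$. By \eqref{eq:rbm}, reflection does not increase $|Y'-Y|$. Hence $|Y'_s-Y_s|\leq\int_0^s|b|$, and $\W_2(\nu,P_s(y,\cdot))^2\leq2s\,\Ent(\nu|P_s(y,\cdot))$.

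For $z\in K$ and $\eta>0$, It\^o's formula and \eqref{eq:rbm} show that $\gamma_{s+\eta-t}(Y_t-z)$, $t\leq s$, is a submartingale. Thus $\E\gamma_\eta(Y_s-z)\geq\gamma_{s+\eta}(y-z)$. Letting $\eta\to0$ gives $P_s(y,\cdot)\geq\mathcal N(y,sI_d)$ on $K$, so $\Ent(\nu|P_s(y,\cdot))\leq\Ent(\nu|\mathcal N(y,sI_d))$.
\end{proof}

\paragraph{Organization of paper}
Section~\ref{sec:mixture} represents Hit-and-Run as a Gaussian scale mixture. Section~\ref{sec:coupling} constructs the coupling, Section~\ref{sec:clock} studies its clock, and Section~\ref{sec:bm} treats the mixing of reflecting Brownian motion. The mixing theorem is stated in Section~\ref{sec:mixing} and proved in Section~\ref{sec:reg}, after the regularization bound. Section~\ref{sec:iso} covers isotropic bodies and examples.

\section{The Hit-and-Run sampler as a Gaussian scale mixture}\label{sec:mixture}

Fix $x$ in the interior of $K$, which the chain almost surely never leaves. Let $\rho(x,z)=\sup\{r:x+rz\in K\}$. For a unit vector $v$, write $\rho_\pm=\rho(x,\pm v)$, so that $\ell=\rho_++\rho_-$ is the length of the chord. The jump $Z=X_1-x$ satisfies
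\begin{equation}\label{eq:jump}
\E_xF(Z)\ =\ \E_v\,\frac2\ell\int_0^{\rho_+}F(rv)\,dr\;.
\end{equation}
For $z=rv$ with $r>0$, we introduce the weights
\[ w_x(z)=\frac r\ell\,1_{\{r<\rho_+\}}\;,\qquad \hat w_x(z)=\frac{(\rho_+-r)^+}{\ell}\;. \]
Both take values in $[0,1]$ and vanish outside $K-x$. With $G\sim\gamma_1$, let
\[ q(x,s)=\gamma_s(K-x)=\PP\bigl(\rho(x,G)^2>s\bigr)\;,\qquad \Psi(x)=\int_0^\infty q(x,s)\log\frac e{q(x,s)}\,ds\;. \]
The function $\Psi$ will bound the error made in one step. Since $u\log(e/u)$ increases on $[0,1]$,
\begin{equation}\label{eq:Psi}
\int_0^\infty p(s)\log\frac e{p(s)}\,ds\ \leq\ \Psi(x)\qquad\text{whenever $0\leq p\leq q(x,\cdot)$.}
\end{equation}

\begin{lemma}\label{lem:mixture}
For bounded measurable $F$, Lipschitz $\varphi$ on $K$, and any measurable family of points $y_s\in K$,
\begin{align}
&\E_xF(Z)\ =\ \int_0^\infty\!\!\int F(z)\,w_x(z)\,\gamma_s(dz)\,\frac{ds}s\;,\label{eq:mix1}\\
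&\pi_\HR\varphi(x)-\varphi(x)\ =\ \int_0^\infty\!\!\int z\cdot\nabla\varphi(x+z)\,\hat w_x(z)\,\gamma_s(dz)\,\frac{ds}s\;,\label{eq:mix2}\\
&\int_0^\infty\!\!\int z\cdot(x-y_s)\,\hat w_x(z)\,\gamma_s(dz)\,\frac{ds}s\ \leq\ 4\Psi(x)\;.\label{eq:drift}
\end{align}
In particular, $(x-y)\cdot\E_xZ\leq4\Psi(x)$ for all $y\in K$.
\end{lemma}

The last assertion is the analogue of the inequality in \eqref{eq:rbm}. Up to a small error, the mean jump acts like a reflection term.

\begin{proof}
The substitution $r=\sqrt s\,|G|$ gives $\int_0^\infty\int F\,d\gamma_s\,\frac{ds}s=2\,\E_v\int_0^\infty F(rv)\frac{dr}r$. This turns \eqref{eq:jump} into \eqref{eq:mix1}. It also gives \eqref{eq:mix2}, because for almost every $v$,
\[ \int_0^{\rho_+}\bigl(\varphi(x+rv)-\varphi(x)\bigr)\,dr\ =\ \int_0^{\rho_+}(\rho_+-r)\,v\cdot\nabla\varphi(x+rv)\,dr\;. \]

To prove \eqref{eq:drift}, let $\alpha(z)=1/\rho(x,z)$ be the gauge of $K-x$. It is convex and positively homogeneous, so for almost all $z$ and all $y\in K$,
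\begin{equation}\label{eq:gauge}
\nabla\alpha(z)\cdot(y-x)\ \leq\ \alpha(y-x)\ \leq\ 1\;.
\end{equation}
We have $\hat w_x(z)=h(\alpha(z),\alpha(-z))$ with $h(a,b)=b(1-a)^+/(a+b)$. For $a<1$,
\[ -\partial_ah=\frac{b(1+b)}{(a+b)^2}\geq0\;,\qquad \partial_bh=\frac{a(1-a)}{(a+b)^2}\geq0\;,\qquad \partial_bh-\partial_ah\leq\frac1{a+b}+1\leq\frac2a\;. \]
Applying \eqref{eq:gauge} at $z$ and at $-z$ yields
\[ (x-y)\cdot\nabla\hat w_x(z)\ \leq\ 2\rho(x,z)\,1_{\{\rho(x,z)>1\}}\;. \]
The function $\hat w_x$ is bounded, compactly supported and locally Lipschitz away from $0$, with gradient $O(1/|z|)$. It therefore lies in $W^{1,1}(\R^d)$. By Gaussian integration by parts, the left-hand side of \eqref{eq:drift} equals
\[ \int_0^\infty\!\!\int(x-y_s)\cdot\nabla\hat w_x\,d\gamma_s\,ds\ \leq\ \E\int_0^{\rho(x,G)^2}\frac{2\rho(x,G)}{\sqrt s}\,ds\ =\ 4\int_0^\infty q(x,s)\,ds\ \leq\ 4\Psi(x)\;. \]
The last assertion follows by taking $\varphi$ linear in \eqref{eq:mix2}.
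\end{proof}

By \eqref{eq:mix1}, we may attach to the jump a \emph{duration} $S$ such that $(S,Z)$ has law $w_x(z)\gamma_s(dz)\,ds/s$. We also set $U=S\,\hat w_x(Z)/w_x(Z)$. The change of variables $\tilde G=Z/\sqrt S$, $\theta=\sqrt S/\rho(x,\tilde G)$ shows that
\begin{equation}\label{eq:SU}
Z=\sqrt S\,\tilde G\;,\qquad S=\theta^2\rho(x,\tilde G)^2\;,\qquad U=\theta(1-\theta)\,\rho(x,\tilde G)^2\;,
\end{equation}
where $\theta$ is uniform on $[0,1]$, and $\tilde G$ is independent of $\theta$ with density $2\rho_+/\ell\leq2$ with respect to $\gamma_1$. This density depends only on the direction of $\tilde G$. Hence $|\tilde G|^2$ is a $\chi^2_d$ variable independent of $Z$, and
\begin{equation}\label{eq:ES}
\E_xS\ =\ \frac{\E_x|Z|^2}{d-2}\ =\ \frac{\E_v(\rho_+^2-\rho_+\rho_-+\rho_-^2)}{3(d-2)}\ \geq\ \frac{\E_v\rho_+^2}{3(d-2)}\ =\ \frac13\int_0^\infty q(x,s)\,ds\;.
\end{equation}
Let $S_k$ and $U_k$ be the variables attached to the step from $X_{k-1}$ to $X_k$. The \emph{clock} of the chain is
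\[ T_n\ =\ S_1+\dots+S_n\;. \]
In stationarity, $\E T_n=n\sigma^2$.

\section{Hit-and-Run in convex bodies}

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $d$, and depend on $K$ only where stated.

\subsection{Coupling of Hit-and-Run with reflecting Brownian motion}\label{sec:coupling}

\begin{theorem}\label{thm:coupling}
Let $K$ be any convex body, of diameter $D$, and let $X_0$ have any law on its interior. Hit-and-Run and its clock can be coupled with a reflecting Brownian motion $Y$ started at $X_0$ so that, for all $n\geq1$,
\[ \E|X_n-Y_{T_n}|^2\ \leq\ 10\sum_{k=0}^{n-1}\E\Psi(X_k)\ \leq\ C\,\E T_n\,\log\frac{e\,nD^2}{\E T_n}\;, \]
where $C$ is an absolute constant.
\end{theorem}

\begin{proof}
Fix an interior point $x$ and $y\in K$, and let $p(s)=\int w_x\,d\gamma_s\leq q(x,s)$. The duration $S$ has law $p(s)\,ds/s$. Given $S=s$, the law $\nu_{x,s}$ of $x+Z$ has density at most $1/p(s)$ with respect to $\mathcal N(x,sI_d)$. By Lemma~\ref{lem:transport},
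\begin{align*}
\W_2\bigl(\nu_{x,s},P_s(y,\cdot)\bigr)^2\ &\leq\ 2s\,\Ent\bigl(\nu_{x,s}\,|\,\mathcal N(y,sI_d)\bigr)\\
&\leq\ |x-y|^2+2(x-y)\cdot\E_x[Z\,|\,S=s]+2s\log\frac1{p(s)}\;.
\end{align*}
Averaging over $S$ and using Lemma~\ref{lem:mixture} and \eqref{eq:Psi}, we obtain
\begin{equation}\label{eq:onestep}
\E_x\W_2\bigl(\nu_{x,S},P_S(y,\cdot)\bigr)^2\ \leq\ |x-y|^2+10\Psi(x)\;.
\end{equation}

Now let $Y$ be given, and construct the chain recursively with independent extra randomness. Given the construction up to step $k$, draw $S_{k+1}$ from the law of the duration at $X_k$. By the strong Markov property, $Y_{T_{k+1}}$ then has conditional law $P_{S_{k+1}}(Y_{T_k},\cdot)$. Draw $X_{k+1}$ given $Y_{T_{k+1}}$ according to an optimal coupling of this law with $\nu_{X_k,S_{k+1}}$. Optimal couplings can be chosen measurably \cite[Corollary~5.22]{Villani}. The sequence $(X_k,S_k)$ has the required law, and iterating \eqref{eq:onestep} proves the first inequality.

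For the second, we use $u\log(e/u)\leq u\log(1/a)+a$ with $a=\eta\min(1,D^2/s)^2$ and $\eta\in(0,1]$. Since $\rho(x,G)=\rho_+/|G|$ and $\rho_+\leq D$,
\[ \int_0^\infty q(x,s)\log^+\frac s{D^2}\,ds\ \leq\ \E_v\rho_+^2\;\E\bigl[|G|^{-2}\log^+|G|^{-2}\bigr]\ \leq\ C\,\frac{\E_v\rho_+^2}{d-2}\;. \]
With \eqref{eq:ES}, this gives $\Psi(x)\leq C\log(e/\eta)\,\E_xS+2\eta D^2$. Sum over the steps and choose $\eta=\E T_n/(nD^2)$.
\end{proof}

\subsection{The clock of Hit-and-Run in non-flat bodies}\label{sec:clock}

For the rest of this section we assume $\Lambda(K)\leq\Lambda$, unless stated otherwise, and constants may depend on $\Lambda$. Let $X\sim\mu$ be independent of $G$, and set
\[ g(z)=\PP(X+z\in K)\;,\quad \bar q(s)=\E\,q(X,s)=\E\,g(\sqrt s\,G)\;,\quad M=\E\|G\|_K\;,\quad n_0=\frac{C_P}{\sigma^2}\;. \]
By Cauchy's formula, $M=\vol_{d-1}(\partial K)/(\sqrt{2\pi}\vol(K))$. For a unit vector $v$, the number $\vol(K)\,g(rv)$ is the integral of $(\ell-r)^+$ over the shadow of $K$ on $v^\perp$. Thus $r\mapsto g(rv)$ is convex on $[0,\infty)$ with slope $-\|v\|_K$ at $0$. By Pr\'ekopa's theorem, $g$ is also log-concave. Therefore
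\begin{equation}\label{eq:cov}
1-\|z\|_K\ \leq\ g(z)\ \leq\ e^{-\|z\|_K}\;.
\end{equation}

\begin{lemma}\label{lem:scale}
We have $c\leq\sigma M\leq C$, $n_0\geq(d-2)/2$, and
\begin{equation}\label{eq:qbar}
1-C\sqrt s/\sigma\ \leq\ \bar q(s)\ \leq\ C(\sigma^2/s)^{5/4}\;.
\end{equation}
For the stationary chain and all $\eta>0$,
\begin{equation}\label{eq:moments}
\mu(\Psi)+\|S_1\|_{L^{9/8}}+\|U_1\|_{L^{9/8}}\leq C\sigma^2\;,\qquad \PP(U_1\leq\eta\sigma^2)\leq C\eta^{1/4}\;.
\end{equation}
\end{lemma}

\begin{proof}
The quantity $\E|G|\,(\E|G|^{-5/2})^{2/5}$ is bounded uniformly in $d\geq3$. Hence \eqref{eq:cov} and \eqref{eq:Lambda} give
\[ 1-M\sqrt s\ \leq\ \bar q(s)\ \leq\ Cs^{-5/4}\,\E\|G\|_K^{-5/2}\ \leq\ C(M\sqrt s)^{-5/2}\;. \]
In stationarity, $X_0$ and $X_1$ are independent uniform points of the chord, so $\E|Z|^2=\E\ell^2/6=\E\rho_+^2/2$. Thus
\begin{equation}\label{eq:sigma}
\sigma^2\ =\ \frac12\int_0^\infty\bar q(s)\,ds\;.
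\end{equation}
This proves $\sigma\asymp1/M$ and \eqref{eq:qbar}. The bound on $n_0$ follows from $\E|Z|^2\leq2\,\E_v\Var(v\cdot X)\leq2C_P$. By Jensen's inequality, $\mu(\Psi)\leq\int\bar q\log(e/\bar q)\,ds\leq C\sigma^2$. The remaining bounds follow from \eqref{eq:SU} and \eqref{eq:qbar}, because the law of $\rho(X_0,\tilde G)^2$ is at most twice the law with tail function $\bar q$.
\end{proof}

To show that the clock concentrates, we need a weak Poincar\'e inequality. We use the auxiliary Gaussian variable of the proximal sampler \cite{LST,CCSW} and a comparison of Dirichlet forms in the spirit of \cite{RU}. For $s>0$, let $(\xi,\xi')$ have the law of $(X,X+\sqrt s\,G)$ conditioned on $X+\sqrt s\,G\in K$. Let $\zeta=\frac12(\xi+\xi'+\sqrt s\,G')$ with an independent $G'\sim\gamma_1$. The triple has a log-concave density proportional to
\[ 1_K(\xi)\,1_K(\xi')\,\gamma_{s/2}(\xi-\zeta)\,\gamma_{s/2}(\xi'-\zeta)\;. \]
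Given $\zeta$, the points $\xi,\xi'$ are independent and identically distributed, with covariance at most $\frac s2I_d$ by the Brascamp--Lieb inequality. For bounded $f$, the gradient of $\E[f(\xi)|\zeta]$ in $\zeta$ is $\frac2s\Cov(f(\xi),\xi\,|\,\zeta)$, whose squared norm is at most $\frac2s\Var(f(\xi)|\zeta)$. If $C_P(\zeta)$ denotes the Poincar\'e constant of $\law(\zeta)$, the law of total variance gives
\begin{equation}\label{eq:three}
\Var f(\xi)\ \leq\ \Bigl(\frac12+\frac{C_P(\zeta)}s\Bigr)\,\E\bigl(f(\xi)-f(\xi')\bigr)^2\;.
\end{equation}
This inequality and \eqref{eq:cov} hold in every convex body.

\begin{lemma}\label{lem:clock}
For every $\eta>0$ there is $C=C(\Lambda,\eta)$ such that for all $n\geq Cn_0$, all bounded $f$, and the stationary chain,
\[ \Var_\mu(\pi_\HR^nf)\leq\eta\,\osc(f)^2\;,\qquad \PP\bigl(|T_n-n\sigma^2|>\eta\,n\sigma^2\bigr)\leq\eta\;. \]
\end{lemma}

\begin{proof}
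We may assume $\eta\leq1$. By \eqref{eq:qbar}, we can choose $s=c\eta^2\sigma^2\leq C_P$ with $\bar q(s)\geq1-\eta/2$. Then $\law(\zeta)\leq2\,\mu*\gamma_{s/2}$, so every $1$-Lipschitz function of $\zeta$ has variance at most $2C_P+s$. By E.~Milman's theorem \cite{Milman}, the Poincar\'e constant of a log-concave measure is at most an absolute constant times the supremum of these variances. Hence $C_P(\zeta)\leq C\,C_P$.

Let $\Pi_v$ be the orthogonal projection in $L^2(\mu)$ that averages over chords parallel to $v$. Then $\pi_\HR=\E_v\Pi_v$ is positive semidefinite, with Dirichlet form $\mathcal E(f)=\E_v\|f-\Pi_vf\|^2_{L^2(\mu)}$. Subtracting the average of $f$ over the chord through $\xi$ and $\xi'$ shows that $\bar q(s)\,\E(f(\xi)-f(\xi'))^2\leq4\mathcal E(f)$. Since $\bar q(s)\law(\xi)\leq\mu$, inequality \eqref{eq:three} yields
\[ \Var_\mu(f)\ \leq\ C\eta^{-2}n_0\,\mathcal E(f)+\tfrac\eta2\osc(f)^2\;. \]
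Apply this to $\pi_\HR^nf$. The spectral theorem gives $\mathcal E(\pi_\HR^nf)\leq\Var_\mu(f)/(2n+1)$, which proves the first claim.

For the second claim, let $S_k'=\min(S_k,A\sigma^2)$ and $h(x)=\E_xS_1'$. By \eqref{eq:moments} and the Markov property,
\[ \E|S_k-S'_k|\leq CA^{-1/8}\sigma^2\;,\qquad |\Cov(S_1',S_{k+2}')|\leq A\sigma^2\Var_\mu(\pi_\HR^kh)^{1/2}\;. \]
Using the first claim with $\eta'$ in place of $\eta$, we obtain
\[ \E\Bigl|\frac{T_n}{n\sigma^2}-1\Bigr|\ \leq\ CA^{-1/8}+A\Bigl(\sqrt{\eta'}+C(\Lambda,\eta')\frac{n_0}n\Bigr)^{1/2}\;. \]
This is at most $\eta^2$ if we choose $A$ large, then $\eta'$ small, and then $n/n_0$ large.
\end{proof}

\subsection{Mixing of reflecting Brownian motion}\label{sec:bm}

We use the following standard properties of reflecting Brownian motion in a convex body. If $f$ is $1$-Lipschitz, then so is $P_tf$, and $f$ has variance at most $t$ under $P_t(y,\cdot)$. These follow from synchronous coupling in \eqref{eq:rbm} and from linearizing the transport inequality in the proof of Lemma~\ref{lem:transport}. Wang's Harnack inequality \cite{Wang} states that, for bounded $h$,
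\begin{equation}\label{eq:harnack}
\bigl(P_th(y)\bigr)^2\ \leq\ e^{|y-y'|^2/t}\,P_t(h^2)(y')\;.
\end{equation}
Finally, if $Y_0\sim\mu$ and $f$ is $1$-Lipschitz, the forward--backward martingale decomposition of Lyons and Zheng \cite[Theorem~5.7.1]{FOT} and Doob's inequality give
\begin{equation}\label{eq:LZ}
\E\sup_{u\leq t}|f(Y_u)-f(Y_0)|^2\ \leq\ 9t\;.
\end{equation}

Let $\omega_t(x)=\W_1(P_t(x,\cdot),\mu)$. We call a time $t$ \emph{$A$-good} if
\[ \mu\bigl(\omega_t\leq A\sqrt{t+C_P}\bigr)\ \geq\ 1/A\;. \]
The next lemma adapts the argument of Pedrotti and Salez \cite{PS} to averaged starting points. It holds in every convex body.

\begin{lemma}\label{lem:bm}
There is an absolute constant $A_0$ such that every $t>t_K$ is $A_0$-good. If $t$ is $A$-good and $\eps,\delta\in(0,1)$, then
\[ \|\omega_t\|_{L^2(\mu)}\leq C(A)\sqrt{t+C_P}\qquad\text{and}\qquad \beta_\BM\bigl((1+\delta)t+C(A,\eps,\delta)\,C_P\bigr)\leq\eps\;. \]
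\end{lemma}

\begin{proof}
If $t>t_K$, the points $x$ with $\TV(P_t(x,\cdot),\mu)\leq3/4$ have measure at least $1/4$. Fix such a point and a $1$-Lipschitz $f$ with $\mu(f)=0$. By Chebyshev's inequality, $P_t(x,\cdot)$ gives mass at least $3/16$ to $\{|f|\leq4\sqrt{C_P}\}$ and at least $15/16$ to $\{|f-P_tf(x)|\leq4\sqrt t\}$. These sets intersect, so $\omega_t(x)\leq4\sqrt t+4\sqrt{C_P}$.

Now let $t$ be $A$-good. The function $\omega_t$ is $1$-Lipschitz, so $\Var_\mu(\omega_t)\leq C_P$, and the $L^2$ bound follows. Let $u=\delta(t+C_P)$ and $r>0$. Coupling $P_t(x,\cdot)$ optimally with $\mu$ and applying \eqref{eq:harnack}, we get for every measurable $E\subset K$
\[ P_{t+u}(x,E)\ \leq\ \omega_t(x)/r+e^{r^2/(2u)}\mu(E)^{1/2}\;. \]
Take for $E$ the set where the density of $P_{t+u}(x,\cdot)$ with respect to $\mu$ exceeds $Q$, so that $\mu(E)\leq1/Q$. On the complement of $E$ we use the spectral gap $1/(2C_P)$. This gives
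\[ \beta_\BM(t+u+t')\ \leq\ \mu(\omega_t)/r+e^{r^2/(2u)}Q^{-1/2}+Q^{1/2}e^{-t'/(2C_P)}\;. \]
Choose $r=3C(A)\sqrt{t+C_P}/\eps$, then $Q$ large, and then $t'/C_P$ large.
\end{proof}

\subsection{Mixing of Hit-and-Run}\label{sec:mixing}

A sequence of bodies has a \emph{cutoff} if $\tmix(\eps)/\tmix(1/2)\to1$ for all $\eps\in(0,1)$.

\begin{theorem}\label{thm:mix}
For all $\Lambda\geq1$ and $\eps,\delta\in(0,1)$, there is $C=C(\Lambda,\eps,\delta)$ such that every convex body $K$ of dimension $d\geq3$ with $\Lambda(K)\leq\Lambda$ satisfies
\begin{equation}\label{eq:thm}
(1-\delta)\,t_K-C\,C_P\ \leq\ \sigma^2\,\tmix(\eps)\ \leq\ (1+\delta)\,t_K+C\,C_P\;.
\end{equation}
A sequence of such bodies with $d\to\infty$ has a cutoff if and only if $t_K/C_P\to\infty$, and in that case \eqref{eq:main} holds.
\end{theorem}

For the ``only if'' part, and in Section~\ref{sec:iso}, we use the recently proved Kannan--Lov\'asz--Simonovits conjecture, see \cite[Theorem~1.1]{BKL}: there is an absolute constant $C$ such that every log-concave probability measure $\nu$ on $\R^d$ satisfies
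\begin{equation}\label{eq:KLS}
C_P(\nu)\ \leq\ C\,\|\Cov(\nu)\|_{\mathrm{op}}\;.
\end{equation}
The bounds \eqref{eq:thm} do not depend on it.

By Theorem~\ref{thm:coupling}, Hit-and-Run is within distance of order $\sqrt{t_K}$ of equilibrium after about $t_K/\sigma^2$ steps. This is far too large for a one-step overlap argument. We show next that $\delta t_K/\sigma^2$ further steps nevertheless produce a warm start. The proof of Theorem~\ref{thm:mix} concludes Section~\ref{sec:reg}.

\subsection{One-step regularization of Hit-and-Run}\label{sec:reg}

Along the heat flow in a convex body, the squared Wasserstein distance to equilibrium decreases at a rate at least equal to the relative entropy. This is the evolution variational inequality \cite{AGS}. Hit-and-Run satisfies the following version, with no assumption on $\Lambda(K)$.

\begin{lemma}\label{lem:evi}
Let $X_0\sim\nu$ for a probability measure $\nu$ on the interior of a convex body $K$, and let $f$ be the density of $\nu\pi_\HR$ with respect to $\mu$. Then
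\[ \W_2(\nu\pi_\HR,\mu)^2\ \leq\ \W_2(\nu,\mu)^2-2\,\E\bigl[U_1\log f(X_1)\bigr]+12\,\nu(\Psi)\;. \]
\end{lemma}

The proof uses Fathi's transport form of the functional Santal\'o inequality \cite[Theorem~1.1]{Fathi}: if $\nu_1,\nu_2$ are probability measures on $\R^d$ and $\nu_2$ is centered, then
\begin{equation}\label{eq:fathi}
\W_2(\nu_1,\nu_2)^2\ \leq\ 2s\,\Ent(\nu_1|\gamma_s)+2s\,\Ent(\nu_2|\gamma_s)\;.
\end{equation}
Its sharp constant is needed, because it produces an exact cancellation.

\begin{proof}
By \eqref{eq:jump}, the transition density is bounded below on $K$ by a positive constant. The same then holds for $f$, so the expectation is well defined. Let $\nabla\psi$ be the Brenier map from $f\mu$ to $\mu$, with $\psi$ convex on $\R^d$ and $\nabla\psi\in K$ almost everywhere. With $\varphi(x)=|x|^2/2-\psi(x)$, Kantorovich duality gives
\begin{equation}\label{eq:dual}
\W_2(\nu\pi_\HR,\mu)^2-\W_2(\nu,\mu)^2\ \leq\ 2\int(\pi_\HR\varphi-\varphi)\,d\nu\;.
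\end{equation}

Fix $x$ and $s$. Let $\hat p(s)=\int\hat w_x\,d\gamma_s\leq q(x,s)$, and let $z$ be a random vector with law $\hat w_x\gamma_s/\hat p(s)$. Define
\[ y_s=\E\nabla\psi(x+z)\in K\;,\qquad u=\nabla\psi(x+z)-y_s\;. \]
Relative entropy does not increase under the map $\nabla\psi$, so
\[ \Ent\bigl(\law(u+y_s)\,|\,\mu\bigr)\ \leq\ \Ent\bigl(\law(x+z)\,|\,f\mu\bigr)\;. \]
Thus the differential entropy of $u$ is at least that of $z$ plus $\E\log f(x+z)$. All these terms are finite, since $z$ has a bounded density and both vectors are bounded. Equivalently,
\[ 2s\,\Ent(\law(u)|\gamma_s)\ \leq\ 2s\,\Ent(\law(z)|\gamma_s)+\E|u|^2-\E|z|^2-2s\,\E\log f(x+z)\;. \]
The vector $u$ is centered and is the gradient of a convex function of $z$, so $(z,u)$ is an optimal coupling. Also, $\Ent(\law(z)|\gamma_s)\leq\log(1/\hat p(s))$. Hence \eqref{eq:fathi} gives
\[ \E|z-u|^2\ \leq\ 4s\log\frac1{\hat p(s)}+\E|u|^2-\E|z|^2-2s\,\E\log f(x+z)\;. \]
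The terms $\E|u|^2$ cancel, leaving
\begin{equation}\label{eq:santalo}
\E\,z\cdot(z-u)\ \leq\ 2s\log\frac1{\hat p(s)}-s\,\E\log f(x+z)\;.
\end{equation}

Now insert $\nabla\varphi(x+z)=(x-y_s)+(z-u)$ into \eqref{eq:mix2}. We bound the first part by \eqref{eq:drift}, and the second by \eqref{eq:santalo} and \eqref{eq:Psi}. This yields
\[ \pi_\HR\varphi(x)-\varphi(x)\ \leq\ 6\Psi(x)-\int_0^\infty\!\!\int\log f(x+z)\,\hat w_x(z)\,\gamma_s(dz)\,ds\;. \]
By the definition of $U_1$, the double integral equals $\E_x[U_1\log f(X_1)]$. We conclude with \eqref{eq:dual}.
\end{proof}

We next turn this into a total variation bound. For $r>0$, let $\mathsf d_r$ be the transport distance for the metric $\min(|x-y|/r,1)$.

\begin{lemma}\label{lem:reg}
Let $\Lambda(K)\leq\Lambda$, $\eps>0$, $A\geq1$ and $r>0$. Suppose that the integers $n,m$ satisfy
\[ \int\mathsf d_r\bigl(\pi_\HR^n(x,\cdot),\mu\bigr)\,\mu(dx)\leq\eps\qquad\text{and}\qquad r^2+C_P\leq A\,m\sigma^2\;. \]
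Then $\beta_\HR(n+m+j)\leq4\eps$ for all $j\geq C(\Lambda,A,\eps)\,n_0$.
\end{lemma}

\begin{proof}
Run the stationary chain up to step $n$. Choose a random point $V$ such that, given $X_0$, the pair $(X_n,V)$ is a $\mathsf d_r$-optimal coupling of $\pi_\HR^n(X_0,\cdot)$ and $\mu$. Then continue the chain with fresh randomness. Let $E$ be the event that
\[ |X_n-V|<r\qquad\text{and}\qquad\PP\bigl(|X_n-V|<r\,\big|\,X_0\bigr)\geq\tfrac12\;. \]
Then $\PP(E^c)\leq2\eps$.

For $x$ with $\PP_x(E)>0$ and $k\geq n$, let $\nu_k^x$ be the law of $X_k$ given $X_0=x$ and $E$. We have $\nu_{k+1}^x=\nu_k^x\pi_\HR$, and we denote the density of this measure by $f_{k+1}^x$. Under the same conditioning, the law $\mu'$ of $V$ is at most $2\mu$. Peyre's inequality $\W_2(\mu',\mu)\leq2\|\mu'-\mu\|_{\dot H^{-1}(\mu)}$ \cite{Peyre} and the Poincar\'e inequality give $\W_2(\mu',\mu)\leq2\sqrt{C_P}$. Hence $\W_2(\nu_n^x,\mu)\leq r+2\sqrt{C_P}$.

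Sum Lemma~\ref{lem:evi} over $m$ steps, multiply by $\PP_x(E)$, and integrate over $x$. Writing $F_k=f_k^{X_0}(X_k)$, we obtain by stationarity and \eqref{eq:moments}
\[ \frac1m\sum_{k=n+1}^{n+m}\E\bigl[1_EU_k\log F_k\bigr]\ \leq\ \frac{(r+2\sqrt{C_P})^2}{2m}+6\mu(\Psi)\ \leq\ CA\sigma^2\;. \]
Fix an index $k$ whose summand is at most $CA\sigma^2$. Since $\PP(E,\,F_k<a)\leq a$ for all $a>0$, H\"older's inequality and \eqref{eq:moments} give $\E[1_EU_k\log^-F_k]\leq C\sigma^2$. Therefore $\E[1_EU_k\log^+F_k]\leq CA\sigma^2$, and
\[ \PP(E,\,F_k>Q)\ \leq\ \PP(U_k\leq\eta\sigma^2)+\frac{CA}{\eta\log Q}\ \leq\ \eps \]
for suitable $\eta$ and $Q$ depending only on $\Lambda,A,\eps$.

Set $h_x=\PP_x(E)f_k^x1_{\{f_k^x\leq Q\}}$, with $h_x=0$ if $\PP_x(E)=0$. Then $0\leq h_x\leq Q$, $\pi_\HR^k(x,\cdot)\geq h_x\mu$, and $\int\mu(h_x)\,\mu(dx)\geq1-3\eps$. By reversibility,
\[ \TV\bigl(\pi_\HR^{k+j}(x,\cdot),\mu\bigr)\ \leq\ 1-\mu(h_x)+\Var_\mu(\pi_\HR^jh_x)^{1/2}\;. \]
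Lemma~\ref{lem:clock} makes the last term at most $\eps$ for $j\geq C(\Lambda,A,\eps)n_0$. Since $\beta_\HR$ is non-increasing, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
We may assume $\delta\leq1/2$. Use the coupling of Theorem~\ref{thm:coupling} with $X_0\sim\mu$. By \eqref{eq:moments},
\begin{equation}\label{eq:statcoupling}
\E|X_n-Y_{T_n}|^2\ \leq\ Cn\sigma^2\;.
\end{equation}
Below, $J$ is a large constant depending only on $\Lambda,\eps,\delta$. Recall that $\sigma^2\leq2C_P$.

\emph{Upper bound.} Let $t=(1+\delta)t_K+JC_P$ and $n=\lceil(1+\delta)t/\sigma^2\rceil$. By Lemmas~\ref{lem:bm} and~\ref{lem:clock},
\[ \beta_\BM(t)\leq\eps\qquad\text{and}\qquad\PP\bigl(T_n\notin[t,3t]\bigr)\leq\eps\;. \]
Let $f:K\to[0,1]$ be $(1/r)$-Lipschitz. Then
\[ \E_xf(X_n)\ \leq\ \frac1r\,\E_x|X_n-Y_{T_n}|+\PP_x\bigl(T_n\notin[t,3t]\bigr)+\E_x\sup_{t\leq u\leq3t}f(Y_u)\;. \]
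By the Markov property and \eqref{eq:LZ}, the last term is at most $\TV(P_t(x,\cdot),\mu)+\mu(f)+3\sqrt{2t}/r$. Taking the supremum over $f$ and integrating over $x$, Kantorovich duality and \eqref{eq:statcoupling} give
\[ \int\mathsf d_r\bigl(\pi_\HR^n(x,\cdot),\mu\bigr)\,\mu(dx)\ \leq\ 2\eps+C\sqrt t/r\;. \]
This equals $3\eps$ for $r=C\sqrt t/\eps$. Lemma~\ref{lem:reg} applies with $m=\lceil\delta t/\sigma^2\rceil$ and $A=C/(\eps^2\delta)$, and shows that
\[ \sigma^2\,\tmix(12\eps)\ \leq\ (1+2\delta)t+C(\Lambda,\eps,\delta)\,C_P\;. \]
Rescaling $\eps$ and $\delta$ proves the upper bound.

\emph{Lower bound.} Let $\eta=1-\eps$, $n=\max(\tmix(\eps),\lceil Jn_0\rceil)$ and $t=(1+\delta)n\sigma^2\geq C_P$. We show that $t$ is good. The points $x$ with
\[ \TV\bigl(\pi_\HR^n(x,\cdot),\mu\bigr)\ \leq\ 1-\eta/2 \]
have measure at least $\eta/2$. By Lemma~\ref{lem:clock}, $\PP(T_n>t)\leq\eta^2/64$. By Markov's inequality and \eqref{eq:statcoupling}, a subset of these points of measure at least $\eta/4$ also satisfies
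\[ \PP_x(T_n>t)\leq\eta/8\qquad\text{and}\qquad\E_x|X_n-Y_{T_n}|^2\leq Ct/\eta\;. \]
Fix such an $x$ and a $1$-Lipschitz $f$ with $\mu(f)=0$. Let $N_u=P_{t-u}f(Y_u)$ and $f^*=\sup_{u\leq t}|P_uf|$. On the event $\{T_n\leq t\}$,
\begin{equation}\label{eq:lower}
|P_tf(x)|\ \leq\ \sup_{u\leq t}|N_u-N_0|+|X_n-Y_{T_n}|+f^*(X_n)\;.
\end{equation}
Under $\PP_x$, the process $N$ is a martingale with $\Var(N_t)\leq t$. By Doob's and Chebyshev's inequalities, for large $A=A(\Lambda,\eps)$, each of the first two terms exceeds $A\sqrt t$ with probability at most $\eta/16$. By \eqref{eq:LZ}, $\|f^*\|_{L^2(\mu)}\leq\sqrt{C_P}+3\sqrt t$. We may therefore assume $\mu(f^*>A\sqrt t)\leq\eta/8$, which gives $\PP_x(f^*(X_n)\leq A\sqrt t)\geq3\eta/8$.

With probability at least $\eta/8$, then, $T_n\leq t$ and all three terms in \eqref{eq:lower} are at most $A\sqrt t$. The left-hand side is deterministic, so $\omega_t(x)\leq3A\sqrt t$. Thus $t$ is $\max(3A,4/\eta)$-good. Lemma~\ref{lem:bm} now gives
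\[ t_K\ \leq\ (1+\delta)^2\sigma^2\,\tmix(\eps)+C(\Lambda,\eps,\delta)\,C_P\;, \]
and rescaling $\delta$ completes the proof of \eqref{eq:thm}.

\emph{Cutoff.} If $t_K/C_P\to\infty$, then \eqref{eq:thm} implies \eqref{eq:main}. Conversely, suppose that $t_K/C_P$ is bounded along a subsequence. Along it, $\tmix(1/2)=O(n_0)$ by \eqref{eq:thm}. By \eqref{eq:KLS}, there is a centered affine function $f$ with unit gradient $e$ and variance $\lambda\geq c\,C_P$. By \eqref{eq:SU}, \eqref{eq:moments} and H\"older's inequality, $\mathcal E(f)=\frac12\E[S_1(e\cdot\tilde G)^2]\leq C\sigma^2$. Since $n_0\to\infty$, we have for large $d$ and all $n$
\[ \lambda\,(1-C/n_0)^n\ \leq\ \E f(X_0)f(X_n)\ \leq\ 2\,\|f\|_{L^4(\mu)}^2\,\beta_\HR(n)^{1/2}\ \leq\ C\lambda\,\beta_\HR(n)^{1/2}\;. \]
Here we used Jensen's inequality for the spectral measure of $f$, the Cauchy--Schwarz inequality for $|\law(X_0,X_n)-\mu\otimes\mu|$, and the equivalence of moments of log-concave variables. Hence $\tmix(\eps)\geq c\,n_0\log(c/\eps)$, which exceeds $2\tmix(1/2)$ for a small fixed $\eps$.
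\end{proof}

\section{Hit-and-Run in isotropic convex bodies}\label{sec:iso}

In isotropic position, both non-flatness and the product condition hold automatically. In this section, constants are absolute.

\begin{theorem}\label{thm:iso}
For every sequence of isotropic convex bodies $K\subset\R^d$ with $d\to\infty$,
\[ \Lambda(K)=O(1)\;,\qquad t_K\geq(1-o(1))\log d\;,\qquad \tmix(\eps)=(1+o(1))\,\frac{t_K}{\sigma^2}\quad\text{for all $\eps\in(0,1)$.} \]
In particular, Hit-and-Run has a cutoff.
\end{theorem}

\begin{proof}
By \eqref{eq:KLS}, $C_P\leq C$. Let $t=t_K+1$. Each coordinate function has variance $1$ and Dirichlet energy $1/2$. By Jensen's inequality for its spectral measure and Lemma~\ref{lem:bm},
\[ d\,e^{-t/2}\ \leq\ \int x\cdot\E_xY_t\;\mu(dx)\ \leq\ \int|x|\,\omega_t(x)\,\mu(dx)\ \leq\ C\sqrt{d\,t}\;. \]
This proves the bound on $t_K$. In view of Theorem~\ref{thm:mix}, it remains to bound $\Lambda(K)$. By Jensen's inequality, $\Lambda(K)\leq M(\E\|G\|_K^{-5/2})^{2/5}$. It therefore suffices to show that, for large $d$,
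\begin{equation}\label{eq:smallball}
\PP\bigl(\|G\|_K\leq uM\bigr)\ \leq\ Cu^3\qquad\text{for all $u>0$.}
\end{equation}
Let $b$ be the maximum of $\|\cdot\|_K$ on the unit sphere, attained at $e$. The supporting hyperplane at $e$ shows that $\|z\|_K\geq b\,|e\cdot z|$ for all $z$.

\emph{Case $b\leq M/10$.} By the Gaussian Poincar\'e inequality, the median $m$ of $\|G\|_K$ is at least $M-b$. The set $B=\{\|z\|_K\leq m\}$ thus has inradius $m/b\geq9$. Lata{\l}a and Oleszkiewicz \cite{LatOle} proved that a symmetric convex set $B$ with inradius $r$ and $\gamma_1(B)\leq1/2$ satisfies $\gamma_1(uB)\leq(2u)^{r^2/4}\gamma_1(B)$ for $u\in[0,1]$. This gives \eqref{eq:smallball}.

\emph{Case $b>M/10$.} For a unit vector $v$, the number $1/\|v\|_K$ is the average of the chord length $\ell$ over the shadow. It is at most $\mu(\ell^2)^{1/2}$, and $\mu(\ell^2)/12\leq\Var(v\cdot X)=1$. Hence $M\geq c\sqrt d$, and so $b\geq c\sqrt d$.

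Suppose that $s$ satisfies $\bar q(4s)>\bar q(s)/8$. We claim that $s\leq C/M^2$. Take $\xi,\xi',\zeta$ as in \eqref{eq:three}. The difference $z=\xi'-\xi$ has the symmetric log-concave density $g\gamma_s/\bar q(s)$. Log-concavity gives $g(2\,\cdot)\leq g^2$, so $\E g(z)\geq\bar q(4s)/\bar q(s)>1/8$. The event $\{g(z)\geq1/16\}$ therefore has probability at least $1/16$. On this event, by \eqref{eq:cov} and the definition of $g$,
\[ |e\cdot z|\leq\frac{\log16}b\qquad\text{and}\qquad\law(\xi\,|\,z)\leq16\,\mu\;. \]
A real log-concave variable of variance $a^2$ has density at most $1/a$ \cite[Lemma~5.5]{LVgeom}. We apply this three times.
\begin{itemize}
\item For $e\cdot z$, it gives $\E(e\cdot z)^2\leq C/b^2$.
\item For a unit vector $v$, Chebyshev's inequality gives $\PP(|v\cdot\xi|\leq6)\geq1/32$, so $\Var(v\cdot\xi)\leq C$. Hence $\Cov(\zeta)\leq(C+s/4)I_d$, and $C_P(\zeta)\leq C(1+s)$ by \eqref{eq:KLS}.
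\item On the event above, the conditional density of $e\cdot\xi$ is at most $16$, so $\Var(e\cdot\xi)\geq c$.
\end{itemize}
Inserting these bounds into \eqref{eq:three} with $f(x)=e\cdot x$ yields $b^2\leq C(1+1/s)$. For large $d$, this forces $s\leq C/b^2\leq C/M^2$, as claimed.

Thus $\bar q(4s)\leq\bar q(s)/8$ for all $s>C/M^2$. Since $\bar q$ is non-increasing, $\bar q(s)\leq C(M\sqrt s)^{-3}$ for all $s$. By \eqref{eq:cov}, $\PP(\sqrt s\,\|G\|_K\leq1/2)\leq2\bar q(s)$, and \eqref{eq:smallball} follows.
\end{proof}

\subsection{Discussion of the cutoff time}\label{sec:examples}

The quantities $\tmix(\eps)$, $\Lambda(K)$ and $t_K/\sigma^2$ are invariant under dilations. Theorem~\ref{thm:iso} therefore applies to cubes and balls of any size.

\paragraph{The cube}
For $K=[-1,1]^d$ we have $g(z)=\prod_i(1-|z_i|/2)^+$, so $\bar q(u^2/d^2)\to e^{-u/\sqrt{2\pi}}$. By \eqref{eq:sigma}, with \eqref{eq:qbar} for domination, $\sigma^2\sim2\pi/d^2$.

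Reflecting Brownian motion has independent coordinates, each with a simple first eigenvalue $\pi^2/8$. The Hellinger affinity between the stationary law of $(Y_0,Y_t)$ and $\mu\otimes\mu$ is therefore
\[ \Bigl(1-\bigl(\tfrac18+o(1)\bigr)e^{-\pi^2t/4}\Bigr)^d\qquad\text{as $t\to\infty$.} \]
Since $\beta_\BM(t)$ is the total variation distance between these two measures, $t_K=4\pi^{-2}\log d+O(1)$. Hence
\[ \tmix(\eps)\ \sim\ \frac2{\pi^3}\,d^2\log d\;. \]

\paragraph{The ball}
For the unit ball, $g(z)=\PP(2|e\cdot X|>|z|)$ for any unit vector $e$. Thus $\E\rho_+^2=4/(d+2)$ and $\sigma^2=2/(d^2-4)$. After rescaling, Theorem~\ref{thm:iso} and \eqref{eq:KLS} give $t_K\geq(1-o(1))d^{-1}\log d$ and $C_P\leq C/d$.

For the matching upper bound, let $Y,Y'$ solve \eqref{eq:rbm} with the same noise. If $|y|=1\geq|y'|$, then $2y\cdot(y-y')\geq|y-y'|^2$. Hence $|Y_t-Y_t'|^2\leq4e^{-L_t-L'_t}$. It\^o's formula for $|Y_t|^2$ gives $2L_t\geq d\,t-1+2\int_0^tY\cdot dB$, and so $\E|Y_t-Y_t'|^2\leq4e^{1-(d-2)t}$. The time $t=\log d/(d-2)$ is therefore $C$-good. By Lemma~\ref{lem:bm}, $t_K\sim d^{-1}\log d$, and
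\[ \tmix(\eps)\ \sim\ \tfrac12\,d\log d\;. \]

\paragraph{Ellipsoids and flat bodies}
For $K=\{x:x\cdot\mathcal C^{-1}x\leq1\}$, the norm $\|z\|_K$ is proportional to $|\mathcal C^{-1/2}z|$. Fix $d$, and let $\mathcal C$ have $j\geq1$ eigenvalues equal to $1$ and the remaining $d-j\geq1$ equal to $\kappa$. As $\kappa\to\infty$, the quantity $\Lambda(K)$ stays bounded exactly when $j\geq3$. This matches the threshold in \cite{BEO} between the ballistic ($j=1$) and superdiffusive ($j=2$) Gaussian examples and the diffusive one ($j=3$). For $j\leq2$, rare long chords dominate $\sigma^2$. Theorem~\ref{thm:coupling} and Lemma~\ref{lem:evi} still apply, but the ratio $\mu(\Psi)/\sigma^2$ is no longer bounded. We do not know whether \eqref{eq:thm} holds for all convex bodies with a constant independent of $\Lambda$.

\begin{thebibliography}{99}
\small
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. 2nd ed., Birkh\"auser, 2008.
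\bibitem{ALZ} F.~Ascolani, H.~Lavenant and G.~Zanella. Entropy contraction of the Gibbs sampler under log-concavity. arXiv preprint, 2024.
\bibitem{BassHsu} R.~F.~Bass and P.~Hsu. The semimartingale structure of reflecting Brownian motion. \emph{Proc. Amer. Math. Soc.} 108 (1990).
\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.
\bibitem{BEO} N.~Bou-Rabee, A.~Eberle and S.~Oberd\"orster. Ballistic convergence in Hit-and-Run Monte Carlo and a coordinate-free randomized Kaczmarz algorithm. arXiv:2412.07643, 2024.
\bibitem{CCSW} Y.~Chen, S.~Chewi, A.~Salim and A.~Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{COLT}, 2022.
\bibitem{ChenEldan} Y.~Chen and R.~Eldan. Hit-and-run mixing via localization schemes. \emph{Discrete Comput. Geom.} (2026).
\bibitem{Diaconis} P.~Diaconis. The cutoff phenomenon in finite Markov chains. \emph{Proc. Natl. Acad. Sci. USA} 93 (1996).
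\bibitem{DGW} H.~Djellout, A.~Guillin and L.~Wu. Transportation cost-information inequalities and applications to random dynamical systems and diffusions. \emph{Ann. Probab.} 32 (2004).
\bibitem{Fathi} M.~Fathi. A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure. \emph{Electron. Commun. Probab.} 23 (2018).
\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes}. 2nd ed., de Gruyter, 2011.
\bibitem{KV} Y.~Kook and S.~S.~Vempala. Spectral gaps of Hit-and-Run and Coordinate Hit-and-Run. arXiv:2608.16878, 2026.
\bibitem{LatOle} R.~Lata{\l}a and K.~Oleszkiewicz. Small ball probability estimates in terms of width. \emph{Studia Math.} 169 (2005).
\bibitem{LST} Y.~T.~Lee, R.~Shen and K.~Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{COLT}, 2021.
\bibitem{LiYau} P.~Li and S.-T.~Yau. On the parabolic kernel of the Schr\"odinger operator. \emph{Acta Math.} 156 (1986).
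\bibitem{LO26} F.~L\"orler and S.~Oberd\"orster. Quantitative convergence of Hit-and-Run beyond log-concavity via variational hypocoercivity. arXiv:2611.30691, 2026.
\bibitem{Lovasz} L.~Lov\'asz. Hit-and-run mixes fast. \emph{Math. Program.} 86 (1999).
\bibitem{LV} L.~Lov\'asz and S.~Vempala. Hit-and-run from a corner. \emph{SIAM J. Comput.} 35 (2006).
\bibitem{LVgeom} L.~Lov\'asz and S.~Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).
\bibitem{Milman} E.~Milman. On the role of convexity in isoperimetry, spectral gap and concentration. \emph{Invent. Math.} 177 (2009).
\bibitem{Pedrotti} F.~Pedrotti. Entropy-Wasserstein regularization, defective local concentration and a cutoff criterion beyond non-negative curvature. arXiv:2601.13259, 2026.
\bibitem{PS} F.~Pedrotti and J.~Salez. A transport approach to the cutoff phenomenon. arXiv:2509.08560, 2025.
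\bibitem{Peyre} R.~Peyre. Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.} 24 (2018).
\bibitem{RU} D.~Rudolf and M.~Ullrich. Comparison of hit-and-run, slice sampler and random walk Metropolis. \emph{J. Appl. Probab.} 55 (2018).
\bibitem{Salez} J.~Salez. Cutoff for non-negatively curved diffusions. arXiv:2501.01304, 2025.
\bibitem{Smith} R.~L.~Smith. Efficient Monte Carlo procedures for generating points uniformly distributed over bounded regions. \emph{Oper. Res.} 32 (1984).
\bibitem{Tanaka} H.~Tanaka. Stochastic differential equations with reflecting boundary condition in convex regions. \emph{Hiroshima Math. J.} 9 (1979).
\bibitem{Villani} C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.
\bibitem{Wang} F.-Y.~Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109 (1997).
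\bibitem{Zhang} R.~Zhang. Hit-and-Run mixes as fast as the ball walk. arXiv:2608.13487, 2026.
\end{thebibliography}

\end{document}
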